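\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[top=3cm,bottom=2cm,right=2cm,left=2cm]{geometry}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{maintheo}{Theorem}

\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Sen}{Sen}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Inf}{Inf}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{\bfseries Tight Hardness for Linear Threshold Influence Maximization\\ and Markovian Coverage Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the influence maximization problem, one chooses $k$ seeds in a network so as to maximize the expected number of vertices that a cascade reaches. Kempe, Kleinberg and Tardos showed in 2003 that the greedy algorithm has ratio $1-e^{-1}$ in both of their basic models, and that this is optimal for independent cascades. For the linear threshold model they proved only NP-hardness, which was later improved to APX-hardness.

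We prove that, under the Unique Games Conjecture, $1-e^{-1}$ is optimal for the linear threshold model too. This holds even for simple undirected graphs in which each vertex weighs its neighbours equally.

Linear threshold influence is a coverage function whose elements are trajectories of a random walk. The usual coverage gadgets do not apply to it, because a walk has no memory. We show that this restriction does not make coverage easier to approximate. For every sublinear, nondecreasing, concave $\varphi$, the Poisson concavity ratio $\alpha_\varphi$ of Barman, Fawzi and Ferm\'e is the approximation threshold of $\varphi$-coverage even when the elements are the trajectories of a single Markov chain.
\end{abstract}

\section{Introduction}

The maximum coverage problem can be approximated within $1-e^{-1}$~\cite{NWF78}, and no better unless $\mathrm{P}=\mathrm{NP}$~\cite{Feige98}. The coverage functions met in applications usually have more structure, and one would like to know which kinds of structure move this threshold. Barman, Fawzi and Ferm\'e~\cite{BFF21} answered the question for structure in the \emph{reward}. Let $\varphi:\mathbb{N}\to\mathbb{R}_+$ be nondecreasing, concave and normalized ($\varphi(0)=0$, $\varphi(1)=1$), and let an element covered $j$ times be worth $\varphi(j)$. They gave an algorithm for this $\varphi$-\textsc{MaxCoverage} problem whose guarantee is the \emph{Poisson concavity ratio}
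\[
\alpha_\varphi:=\inf_{x\in\mathbb{N}^*}\frac{\E[\varphi(\Poi(x))]}{\varphi(x)}\ ,
\]
and they proved matching NP-hardness when $\varphi(j)=o(j)$. Their hard instances are set systems built for the purpose.

This work is about structure in the \emph{set system}. Our main example is the \emph{linear threshold model} of Kempe, Kleinberg and Tardos~\cite{KKT03}. Each vertex $u$ of a network gives a weight $w_{uv}\ge0$ to each in-neighbour $v$, with $\sum_v w_{uv}\le1$, and draws an independent uniform threshold in $[0,1]$. A seed set $S$ is active at the start. A vertex becomes active once the weight of its active in-neighbours reaches its threshold. The goal is to choose $k$ seeds that maximize $\sigma(S)$, the expected final number of active vertices. On a simple undirected graph we always take $w_{uv}=1/\deg(u)$.

The model has an equivalent description~\cite{KKT03}. Start a walk at $u$, move according to the weights (stopping with the leftover probability), and stop at the first repeated vertex. Then
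\begin{equation}\label{eq:live}
\sigma(S)=\sum_{u}\Prob(\text{the walk from $u$ visits $S$})\ .
\end{equation}
Thus $\sigma$ is a coverage function, and the greedy algorithm achieves $1-e^{-1}-\varepsilon$. It is a very special coverage function, because a trajectory that passes through a vertex forgets where it came from. Our main result is that this does not help.

\begin{maintheo}\label{theo:LT}
Assume the Unique Games Conjecture. For every $\varepsilon>0$, given a simple undirected graph $G$ and an integer $k$, it is NP-hard to distinguish between the following cases in the linear threshold model:
\begin{itemize}
\item[\textbf{YES:}] Some set $S$ of at most $k$ seeds has $\sigma(S)\ge(1-\varepsilon)|V(G)|$.
\item[\textbf{NO:}] Every set $S$ of seeds has $\sigma(S)\le\big(1-e^{-|S|/k}+\varepsilon\big)|V(G)|$.
\end{itemize}
In particular, it is NP-hard to approximate linear threshold influence maximization within any constant factor greater than $1-e^{-1}$.
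\end{maintheo}

With $tk$ seeds, the greedy algorithm reaches a fraction $1-e^{-t}-\varepsilon$ of the best influence of $k$ seeds. Theorem~\ref{theo:LT} shows that this trade-off is optimal for every $t$.

The proof gives a statement about all concave rewards. In the $\varphi$-\textsc{MarkovCoverage} problem, we are given an acyclic Markov chain and an integer $k$. We look for a set $S$ of $k$ states that maximizes $\E[\varphi(|S\cap\Gamma|)]$, where $\Gamma$ is the set of states that the chain visits. This is the case of $\varphi$-\textsc{MaxCoverage} in which the elements are the trajectories, weighted by their probabilities.

\begin{maintheo}\label{theo:phi}
Assume the Unique Games Conjecture. Let $\varphi$ be normalized, nondecreasing and concave, with $\varphi(j)=o(j)$. For every $\varepsilon>0$, it is NP-hard to approximate $\varphi$-\textsc{MarkovCoverage} within $\alpha_\varphi+\varepsilon$, even when the length of the trajectories is bounded by a constant depending on $\varphi$ and $\varepsilon$.
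\end{maintheo}

Trajectories of bounded length can be listed in polynomial time. The algorithm of~\cite{BFF21} therefore achieves $\alpha_\varphi$ on these instances, and Theorem~\ref{theo:phi} is tight.

\paragraph{Applications and related work}
The other basic model of~\cite{KKT03}, the independent cascade, contains maximum coverage, so its threshold on directed graphs is $1-e^{-1}$. For the linear threshold model, \cite{KKT03} proved NP-hardness of exact optimization. The strongest earlier lower bound that we know of is due to Schoenebeck and Tao~\cite{ST19}, who proved APX-hardness for both models on undirected graphs. On the algorithmic side, Khanna and Lucier~\cite{KL14} showed that the greedy algorithm beats $1-e^{-1}$ by a constant for undirected independent cascades. Schoenebeck, Tao and Yu~\cite{STY20} showed that it does not do so for undirected linear thresholds. Theorem~\ref{theo:LT} extends their conclusion from the greedy algorithm to all polynomial-time algorithms. It also shows that the two models have different thresholds on undirected graphs; see Table~\ref{tab:summary}.

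\begin{table}[!h]
\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Model & Algorithm & Earlier hardness & This work\\
\hline
Independent cascade, directed & $1-e^{-1}$ \cite{KKT03} & $1-e^{-1}$ \cite{KKT03} & \\
Independent cascade, undirected & $1-e^{-1}+c$ \cite{KL14} & $1-c$ \cite{ST19} & \\
Linear threshold, directed & $1-e^{-1}$ \cite{KKT03} & $1-c$ \cite{ST19} & $1-e^{-1}$\\
Linear threshold, undirected & $1-e^{-1}$ \cite{KKT03} & $1-c$ \cite{ST19} & $1-e^{-1}$\\
\hline
\end{tabular}
\end{center}
\caption{Approximability of influence maximization, up to an arbitrary $\varepsilon>0$. Each $c$ is a small positive constant. The last column assumes the Unique Games Conjecture.}
\label{tab:summary}
\end{table}

The hardness result of~\cite{BFF21} builds on Feige's partitioning gadget and on its extensions to multi-coverage~\cite{BFGG20} and to approval voting~\cite{DMMS20}. Our reduction uses no such gadget. Its starting point is the noise test of Khot, Kindler, Mossel and O'Donnell~\cite{KKMO07}, analyzed with the Majority Is Stablest theorem~\cite{MOO10}. The idea of cyclically shifting a long code comes from the hardness proofs of Svensson~\cite{Svensson13} and of Guruswami and Lee~\cite{GL16} for vertex deletion problems.

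\paragraph{Remarks on the Markov restriction}
In Feige's YES instances, $k$ sets cover every element. No reduction of that kind can exist for Markov chains unless $\mathrm{P}=\mathrm{NP}$, because deciding whether $k$ states meet every trajectory is a minimum cut problem. There is a second obstacle. If a state reveals how many steps the walk has made, then the states of any one step form a set that no walk visits twice, and this is as efficient as the intended solution. A hard instance must hide the time from the algorithm, while the intended solution must still be able to count steps.

\paragraph{Proof techniques and organization}
Section~\ref{sec:once} proves a weak gap for the problem of finding a set that the walk visits \emph{exactly once}. Our chain has a public clock, which is slightly noisy, and a counter modulo $q$, which can be read only with a good labeling of a unique game. A set that uses the counter errs about $\sqrt q$ times less often than any set that cannot read it. Both error probabilities are very small. For the lower bound we shift the clock one unit at a time until the time of the visit changes, and then splice two trajectories into one with two visits.

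Section~\ref{sec:nest} turns this large ratio between two small errors into the optimal gap. We nest the chain inside itself many times. The intended solution survives all the levels. In a NO instance, a potential function shows that at some level the visits come from independent blocks, each of which is unlikely to contain one. The number of visits is then close to a mixture of compound Poisson variables, which is how $\alpha_\varphi$ appears.

Section~\ref{sec:applications} realizes these chains in undirected graphs and proves Theorem~\ref{theo:LT}. The Unique Games Conjecture is used only through Proposition~\ref{prop:cyclic}, which is proved in Appendix~\ref{app:cyclic}.

\section{Hardness of Visiting a Set Exactly Once}
\label{sec:once}

\begin{defi}[Chain]
A \emph{chain of height $H$} consists of a finite set $V$, a rank function $r:V\to[H]$, a probability distribution $\nu$ on $V$, and a substochastic matrix $P$ such that $P(u,v)>0$ implies $r(u)<r(v)$. The walk starts at a state drawn from $\nu$. From $u$, it moves to $v$ with probability $P(u,v)$ and stops with probability $P(u,\bot):=1-\sum_vP(u,v)$. We write $\Gamma$ for the set of visited states, $\pi_v:=\Prob(v\in\Gamma)$, and $K_S:=|S\cap\Gamma|$ for $S\subseteq V$.
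\end{defi}

In all our reductions, the height is a constant and the entries of $\nu$ and $P$ have a common denominator $Q$ of polynomial magnitude. We regard these two properties as part of every hardness statement about chains. Note that each $\pi_v$ is then a multiple of $Q^{-H}$.

The aim of this section is the following theorem.

\begin{maintheo}\label{theo:once}
Assume the Unique Games Conjecture. For every $C\ge1$ there is an $\eta\in(0,1)$ such that, given a chain, it is NP-hard to distinguish between:
\begin{itemize}
\item[\textbf{YES:}] Some $S\subseteq V$ has $\E|K_S-1|\le\eta/C$.
\item[\textbf{NO:}] Every $S\subseteq V$ has $\Prob(K_S\ne1)\ge\eta$.
\end{itemize}
\end{maintheo}

\subsection{Cyclic Systems}

\begin{defi}
A \emph{$q$-cyclic system} is a finite set $Z$ with an action of $\Z_q$, written $z\mapsto z+j$, together with a symmetric, positive semidefinite, stochastic matrix $T$ on $Z$ such that $T(z+1,z'+1)=T(z,z')$. For $b:Z\to\{0,1\}$, a uniform $z\in Z$ and $z'\sim T(z,\cdot)$, we put
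\[
\Sen_T(b):=\Prob\big(b(z)\ne b(z')\big)\ ,\qquad \Sen_+(b):=\Prob\big(b(z)\ne b(z+1)\big)\ .
\]
\end{defi}

We have $\Sen_T(b)=2\langle b,(I-T)b\rangle$ for the uniform measure, and the eigenvalues of $T$ lie in $[0,1]$. Hence
\begin{equation}\label{eq:psd}
\Sen_T(b)\le\Sen_{T^2}(b)\ .
\end{equation}

\begin{prop}\label{prop:cyclic}
Assume the Unique Games Conjecture. Fix an integer $q\ge2$ and a rational $\xi\in(0,1)$. Given a $q$-cyclic system whose entries have a common denominator of polynomial magnitude, it is NP-hard to distinguish between:
\begin{itemize}
\item[\textbf{YES:}] There is a map $\ell:Z\to\Z_q$ with $\ell(z+1)=\ell(z)+1$ for all $z$, and $\Prob(\ell(z')\ne\ell(z))\le2\xi$.
\item[\textbf{NO:}] Every $b:Z\to\{0,1\}$ satisfies $\Sen_+(b)^2\le4\big(\Sen_T(b)+\xi\big)/\sqrt\xi$.
\end{itemize}
\end{prop}

The proof is in Appendix~\ref{app:cyclic}.

\subsection{The Reduction}

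We now prove Theorem~\ref{theo:once}. The parameters are:
\begin{itemize}
\item an integer $q\ge(240C)^2$, and $n:=q+4$,
\item $M:=q^{11}$,
\item $\xi:=1/(q^3M)$ and $\eta:=1/(60M)$.
\end{itemize}
Given a system $(Z,T)$ from Proposition~\ref{prop:cyclic}, consider two independent processes.
\begin{itemize}
\item \emph{The counter.} The point $z_0$ is uniform in $Z$, and $z_{t+1}:=z_t'+1$ with $z_t'\sim T(z_t,\cdot)$. Each $z_t$ is uniform.
\item \emph{The clock.} The integer $\tau_0$ is uniform in $I:=\{-3M,\dots,-1\}$, and $\tau_t:=\tau_{t-1}+\Delta_t$. The increments are independent, with $\Prob(\Delta_t=M+j)$ proportional to $2^{-|j|}$ for $|j|\le q$, and zero otherwise.
\end{itemize}
Each increment has mean $M$ and variance at most $4$. Call an increment \emph{extreme} if it equals $M\pm q$; this has probability at most $2^{-q}$.

Put $v_t:=(z_t,\tau_t)$. Our chain is the Markov process $(v_t)$ observed while it lies in
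\[
V:=Z\times\{0,\dots,qM-1\}\ ,
\]
with rank $r(z,\tau):=\tau+1$. The clock is increasing, $\tau_0<0$, and $\tau_n\ge-3M+n(M-q)\ge qM$. So $V$ is visited during an interval of times within $\{1,\dots,n-1\}$. The initial distribution $\nu$ is the law of the first state in $V$.

\subsubsection{Completeness}

Let $\ell$ be as in the YES case, and take $S:=\{(z,\tau)\in V:\ell(z)=0\}$.

The number $|\Gamma|$ depends only on the clock. Since the increments lie in $[M-q,M+q]$, we have $|\Gamma|\in\{q-1,q,q+1\}$. Let $t_0\in\{1,2,3,4\}$ be the first time with $\tau_{t_0}\ge0$. Then $|\Gamma|=q$ if and only if $\tau_{t_0+q-1}<qM\le\tau_{t_0+q}$. If this fails, then for some $t\in\{t_0-1,t_0\}$ exactly one of the numbers $\tau_t$ and $\tau_{t+q}-qM$ is negative. For fixed $t$ and fixed increments, this happens for at most $|\tau_{t+q}-\tau_t-qM|$ of the $3M$ values of $\tau_0$. By the bound on the variance,
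\[
\Prob(|\Gamma|\ne q)\le\sum_{t=0}^4\frac{\E|\tau_{t+q}-\tau_t-qM|}{3M}\le\frac{10\sqrt q}{3M}\ .
\]

Except with probability $2n\xi$, we have $\ell(z_t)=\ell(z_0)+t$ for all $t\le n$. Suppose that this holds. If $|\Gamma|=q$, then $K_S=1$. If $|\Gamma|=q\pm1$, then $|K_S-1|\le1$, and $K_S\ne1$ for only one value of $\ell(z_0)$, which is determined by the clock. The label $\ell(z_0)$ is uniform and independent of the clock. As $|K_S-1|\le n$ in all cases,
\[
\E|K_S-1|\le\frac1q\cdot\frac{10\sqrt q}{3M}+2n^2\xi\le\frac{4}{M\sqrt q}\le\frac\eta C\ .
\]

\subsubsection{Soundness}

Assume the NO case of Proposition~\ref{prop:cyclic}. Suppose, for a contradiction, that some $S\subseteq V$ has
\[
\delta:=\Prob(K_S\ne1)<\frac1{60M}\ .
\]
We bound the following quantity from both sides:
\[
\Lambda:=\sum_{t=0}^{n-1}\Prob\big((z_t,\tau_t)\in S\text{ and }(z_t,\tau_{t+1})\in S\big)\ .
\]
It measures how often a state of $S$ remains in $S$ when the clock advances and the counter does not. The lower bound uses only the noise in the clock.

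\begin{lem}\label{lem:lower}
$\Lambda\ge1/6$.
\end{lem}

\begin{proof}
For $a\in I$, let $\gamma^a$ be the trajectory $(z_t,\,a+\Delta_1+\dots+\Delta_t)_{0\le t\le n}$. These trajectories share their counter and their increments. Call $\gamma^a$ \emph{good} if it visits $S$ exactly once, and then let $t(a)<n$ be the time of the visit. If $\delta_a$ is the probability that $\gamma^a$ is not good, then $\sum_{a\in I}\delta_a=3M\delta$.

Fix $a$ with $a,a+1\in I$. Consider the event that none of $\Delta_1,\dots,\Delta_n$ is extreme, both $\gamma^a$ and $\gamma^{a+1}$ are good, and $t(a)<t(a+1)$. Given an outcome in this event, increase $\Delta_{t(a)+1}$ by one. The new outcome is at least half as likely as the old one. Its trajectory from $a$ follows the old $\gamma^a$ up to time $t(a)$ and the old $\gamma^{a+1}$ afterwards, so it visits $S$ twice. This map on outcomes is injective, because $t(a)$ can be read off as the time of the first visit. The event therefore has probability at most $2\delta_a$.

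If $t(a+1)<t(a)$ instead, decrease $\Delta_{t(a+1)+1}$ by one and look at the trajectory from $a+1$. The same argument gives the bound $2\delta_{a+1}$.

Let $\mathcal G$ be the event that all the $\gamma^a$ are good and all the times $t(a)$ are equal. We have shown that
\[
\Prob(\mathcal G)\ge1-n2^{-q}-3M\delta-12M\delta\ge\frac12\ .
\]
The event $\mathcal G$ is independent of $\tau_0$. Let $\Delta'$ be one more independent increment. With probability $1/3$ we have $\tau_0<-2M$, and then $\tau_0+\Delta'\in I$. If $\mathcal G$ holds as well, there is a time $t<n$ at which both $(z_t,\tau_t)$ and $(z_t,\tau_t+\Delta')$ lie in $S$. For each fixed $t$, the triples $(z_t,\tau_t,\tau_t+\Delta')$ and $(z_t,\tau_t,\tau_{t+1})$ have the same law. A union bound over $t$ gives $\Lambda\ge\Prob(\mathcal G)/3$.
\end{proof}

The upper bound expresses that $S$ cannot read the counter.

\begin{lem}\label{lem:upper}
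$\Lambda<1/6$.
\end{lem}

\begin{proof}
For $(z,\tau)\in Z\times\Z$, put $b_\tau(z):=1$ if the process started at $(z,\tau)$ visits $S$ with probability at least $1/2$, and $b_\tau(z):=0$ otherwise. The starting point counts as visited, so $b_\tau(z)=1$ for $(z,\tau)\in S$.

Fix $t<n$ and write $\tau:=\tau_{t+1}$. Let $J$ be the indicator of the event that none of $v_0,\dots,v_t$ is in $S$. Condition on $v_0,\dots,v_{t+1}$ and apply the Markov property. If $J=1$ and $b_\tau(z_{t+1})=0$, then $K_S=0$ with probability at least $1/2$. If $J=0$ and $b_\tau(z_{t+1})=1$, then $K_S\ge2$ with probability at least $1/2$. Hence
\begin{equation}\label{eq:predict}
\Prob\big(b_\tau(z_{t+1})\ne J\big)\le2\delta\ .
\end{equation}

Draw a second, conditionally independent successor $\tilde z_{t+1}$ of $z_t$. It satisfies~\eqref{eq:predict} with the same $J$ and $\tau$. The pair $(z_{t+1},\tilde z_{t+1})$ is independent of $\tau$. It is distributed as a step of $T^2$ from a uniform point, because $T$ is symmetric and commutes with the shift. By~\eqref{eq:psd},
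\[
\E_\tau[\Sen_T(b_\tau)]\le\E_\tau[\Sen_{T^2}(b_\tau)]\le4\delta\ .
\]
Since $4\delta+\xi\le1/M$, the NO case of Proposition~\ref{prop:cyclic} and Jensen's inequality give
\[
\E_\tau[\Sen_+(b_\tau)]\le2\Big(\frac{4\delta+\xi}{\sqrt\xi}\Big)^{1/2}\le2\Big(\frac{q^3}M\Big)^{1/4}=\frac2{q^2}\ .
\]
One passes from $z_t$ to $z_{t+1}$ by a step of $T$ followed by a shift. Therefore
\begin{equation}\label{eq:invariant}
\Prob\big(b_\tau(z_t)\ne b_\tau(z_{t+1})\big)\le4\delta+\frac2{q^2}\ .
\end{equation}

If $(z_t,\tau_t)\in S$ and $(z_t,\tau)\in S$, then $J=0$ and $b_\tau(z_t)=1$. One of the events in~\eqref{eq:predict} and~\eqref{eq:invariant} must then occur. Summing over $t$, we get $\Lambda\le n(6\delta+2/q^2)\le3n/q^2<1/6$.
\end{proof}

Lemmas~\ref{lem:lower} and~\ref{lem:upper} contradict each other. This proves Theorem~\ref{theo:once}.\qed

\section{Hardness of Approximation for $\varphi$-\textsc{MarkovCoverage}}
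\label{sec:nest}

It is convenient to allow fractional solutions. Given a chain and a vector $p\in[0,1]^V$, \emph{mark} each state $v$ independently with probability $p_v$. Let $K_p$ be the number of marked states in $\Gamma$, so that $\E K_p=\sum_v\pi_vp_v$.

We extend $\varphi$ to $\mathbb{R}_+$ by linear interpolation and write $g_\varphi(y):=\E[\varphi(\Poi(y))]$. The first two derivatives of $g_\varphi$ are averages of the first and second differences of $\varphi$. Hence $g_\varphi$ is nondecreasing and concave, as noted in~\cite{BFF21}.

\begin{maintheo}\label{theo:poisson}
Assume the Unique Games Conjecture. Fix an integer $x\ge1$ and $\theta\in(0,1)$. Given a chain, it is NP-hard to distinguish between:
\begin{itemize}
\item[\textbf{YES:}] Some set $S$ of states has $\Prob(K_S=x)\ge1-\theta$ and $\E K_S\le(1+\theta)x$.
\item[\textbf{NO:}] For every vector $p$, with $y:=\E K_p$, and every normalized nondecreasing concave $\varphi$,
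\[
\E[\varphi(K_p)]\le g_\varphi(y)+y\,\theta\,\varphi(1/\theta)\ .
\]
\end{itemize}
\end{maintheo}

For $\varphi(j)=\min\{j,1\}$, the NO case reads
\begin{equation}\label{eq:void}
\Prob(K_p\ge1)\le1-e^{-y}+\theta y\ .
\end{equation}

\subsection{Nested Chains}

We prove Theorem~\ref{theo:poisson} by a reduction from Theorem~\ref{theo:once}, applied with $C:=74x/\theta^2$. Let $\eta$ be the constant that it provides, and put $d:=\lceil36/(\theta\eta)\rceil$. Then
\begin{equation}\label{eq:depth}
\frac{36}\theta\le d\eta\le\frac{37}\theta\ .
\end{equation}
Call the chain $(V,\nu,P)$ of Theorem~\ref{theo:once} the \emph{base chain}.

For $0\le j\le d$, a \emph{node of level $j$} is an element of $[x]\times V^j$. Define random sets of nodes $\Gamma_0,\dots,\Gamma_d$ as follows. Let $\Gamma_0:=[x]$. For each $\mathbf u\in\Gamma_j$, run an independent copy of the base chain, and put $(\mathbf u,v)$ in $\Gamma_{j+1}$ for every state $v$ that this copy visits. The \emph{nested chain} has the nodes of level $d$ as its states, and it visits $\Gamma_d$ in lexicographic order of ranks.

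This process is a chain. From the state $(i,v_1,\dots,v_d)$, it tries to move $v_d$ by one step of $P$. If that coordinate stops, it tries $v_{d-1}$, and so on. If all of them stop, it increases $i$, or stops if $i=x$. The coordinates to the right of the one that moved are then redrawn independently from $\nu$. Since $x$ and $d$ are constants, the nested chain has constant height, polynomial size, and a common denominator of polynomial magnitude.

\subsubsection{Completeness}

Let $S_0$ be the set given by the YES case of Theorem~\ref{theo:once}, and take $S:=[x]\times S_0^d$. By~\eqref{eq:depth}, we have $d\eta/C\le\theta/(2x)$. Independence of the copies gives
\[
\Prob(K_S=x)\ge(1-\eta/C)^{xd}\ge1-\theta\ ,\qquad
\E K_S\le x(1+\eta/C)^d\le xe^{\theta/2}\le(1+\theta)x\ .
\]

\subsubsection{Soundness}

Assume that the base chain is in the NO case. We first measure the effect of one level, using the function $c(s):=3s+s^2$.

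\begin{lem}\label{lem:level}
Let $p\in[0,1]^V$, let $\Gamma$ be the trajectory of the base chain, and put $\bar p:=\E\big[1-\prod_{v\in\Gamma}(1-p_v)\big]$. Then
\[
\E\Big[\sum_{v\in\Gamma}c(p_v)\Big]\ge c(\bar p)+\frac\eta{18}\,\bar p^{\,2}\ .
\]
\end{lem}

\begin{proof}
Put $A:=1-\prod_{v\in\Gamma}(1-p_v)$ and $R:=\sum_{v\in\Gamma}p_v-A$. Build these quantities by adding the states of $\Gamma$ one at a time, in any order. Adding $v$ increases $A$ by $p_v(1-A)$ and $R$ by $p_vA$. It increases $A^2-\sum_u p_u^2$ by at most $2p_vA$. So $R$ never decreases, and at the end
\begin{equation}\label{eq:squares}
A^2-\sum_{v\in\Gamma}p_v^2\le2R\ .
\end{equation}
It follows that $\sum_{v\in\Gamma}c(p_v)\ge c(A)+R$. Since $\E A=\bar p$,
\[
\E\Big[\sum_{v\in\Gamma}c(p_v)\Big]-c(\bar p)\ge\E\big[R+(A-\bar p)^2\big]\ .
\]

Let $S:=\{v:p_v\ge\bar p/4\}$. We have $\Prob(K_S\ne1)\ge\eta$, so it suffices to show that $R+(A-\bar p)^2\ge\bar p^{\,2}/18$ whenever $K_S\ne1$.
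\begin{itemize}
\item If $K_S\ge2$, add two states of $S$ first. This gives $R\ge\bar p^{\,2}/16$.
\item If $K_S=0$ and $A\le\bar p/2$, then $(A-\bar p)^2\ge\bar p^{\,2}/4$.
\item If $K_S=0$ and $A>\bar p/2$, then $\sum_{v\in\Gamma}p_v^2\le\frac{\bar p}4(A+R)$. By~\eqref{eq:squares}, we get $\frac94R\ge A(A-\bar p/4)\ge\bar p^{\,2}/8$.\qedhere
\end{itemize}
\end{proof}

Now fix a vector $p$ on the states of the nested chain. We may assume that $y=\E K_p>0$. For a visited node $\mathbf u$, let $K(\mathbf u)$ be the number of marked visited states with prefix $\mathbf u$. Extend $p$ to all nodes by letting $p(\mathbf u)$ be the probability that $K(\mathbf u)\ge1$ when the construction is run below $\mathbf u$. For a node of level less than $d$,
\[
p(\mathbf u)=\E\Big[1-\prod_{v\in\Gamma}\big(1-p(\mathbf u,v)\big)\Big]\ ,
\]
where $\Gamma$ is the trajectory of the base chain.

\begin{lem}\label{lem:thin}
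There is a level $j<d$ with $\E\big[\sum_{\mathbf u\in\Gamma_j}p(\mathbf u)^2\big]\le2\theta y$.
\end{lem}

\begin{proof}
Put $\Psi_j:=\E\big[\sum_{\mathbf u\in\Gamma_j}c(p(\mathbf u))\big]$. Lemma~\ref{lem:level}, applied at each node of level $j$, gives
\[
\Psi_{j+1}-\Psi_j\ge\frac\eta{18}\,\E\Big[\sum_{\mathbf u\in\Gamma_j}p(\mathbf u)^2\Big]\ .
\]
Moreover, $\Psi_0\ge0$ and $\Psi_d\le4y$. So for some $j<d$ the expectation on the right is at most $72y/(d\eta)$, and~\eqref{eq:depth} concludes.
\end{proof}

Fix such a level $j$ and condition on $\Gamma_j$. Then $K_p$ is the sum of the independent variables $K(\mathbf u)$, $\mathbf u\in\Gamma_j$. We compare it with a compound Poisson variable by the classical coupling. Ignore the nodes with $p(\mathbf u)=0$. For each other node, independently:
\begin{itemize}
\item Let $Y_{\mathbf u,1},Y_{\mathbf u,2},\dots$ be independent copies of $K(\mathbf u)$ conditioned to be positive.
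\item Independently of these, couple a Bernoulli variable $B_{\mathbf u}$ and a Poisson variable $N_{\mathbf u}$, both of mean $p(\mathbf u)$, so that $N_{\mathbf u}\ge1$ implies $B_{\mathbf u}=1$.
\end{itemize}
We may write $K_p=\sum_{\mathbf u}B_{\mathbf u}Y_{\mathbf u,1}$. Put $K^*:=\sum_{\mathbf u}\sum_{i\le N_{\mathbf u}}Y_{\mathbf u,i}$, which has the same conditional mean as $K_p$. We have $K_p\le K^*$ outside the event $\mathcal E$ that some node has $B_{\mathbf u}=1$ and $N_{\mathbf u}=0$. Thus
\begin{equation}\label{eq:split}
\E[\varphi(K_p)]\le\E[\varphi(K^*)]+\E[\varphi(K_p)\mathbf 1_{\mathcal E}]\ .
\end{equation}

Given $\Gamma_j$, the variable $K^*$ has the law of a finite sum $\sum_{s\ge1}s\Poi(\lambda_s)$ of independent terms. If $X_1,\dots,X_s$ are independent copies of $\Poi(\lambda_s)$, then $X_1+\dots+X_s$ is the average of $sX_1,\dots,sX_s$. By concavity, replacing the term $s\Poi(\lambda_s)$ with $\Poi(s\lambda_s)$ cannot decrease the expectation of $\varphi$. Doing this for every $s$, and then using the concavity of $g_\varphi$, we obtain
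\[
\E[\varphi(K^*)]\le\E\big[g_\varphi\big(\E[K_p\mid\Gamma_j]\big)\big]\le g_\varphi(y)\ .
\]

For the last term of~\eqref{eq:split}, the inequality $s-1+e^{-s}\le s^2/2$ and Lemma~\ref{lem:thin} give $\beta:=\Prob(\mathcal E)\le\theta y$. If $\beta=0$, the term vanishes. Otherwise, Jensen's inequality and the fact that $\varphi(s)/s$ is nonincreasing give
\[
\E[\varphi(K_p)\mathbf 1_{\mathcal E}]\le\beta\,\varphi(y/\beta)\le y\,\theta\,\varphi(1/\theta)\ .
\]
This proves Theorem~\ref{theo:poisson}.\qed

\subsection{Cardinality Constraints}
\label{sec:clones}

Theorem~\ref{theo:poisson} measures a set by its expected number of visits. To measure it by its size, put $N:=Q^H$ and replace each state $v$ by $\pi_vN$ \emph{clones}. Whenever the walk enters $v$, it now enters a uniformly random clone of $v$. Every clone is visited with probability $1/N$. If a set $S$ contains a fraction $p_v$ of the clones of each $v$, then its number of visits has the law of $K_p$, and $\E K_p=|S|/N$.

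\begin{proof}[Proof of Theorem~\ref{theo:phi}]
Choose $x\in\mathbb{N}^*$ with $g_\varphi(x)\le(\alpha_\varphi+\varepsilon/2)\varphi(x)$. Take the chain of Theorem~\ref{theo:poisson}, clone it, and put $k:=\lfloor(1+\theta)xN\rfloor$. In the YES case, the clones of the given set number at most $k$, so the optimum is at least $(1-\theta)\varphi(x)$. In the NO case, every set of $k$ clones has value at most
\[
g_\varphi\big((1+\theta)x\big)+2x\,\theta\,\varphi(1/\theta)\le(1+\theta)\,g_\varphi(x)+2x\,\theta\,\varphi(1/\theta)\ .
\]
Since $\varphi$ is sublinear, $\theta\varphi(1/\theta)\to0$ as $\theta\to0$. For small $\theta$, the ratio of the two bounds is less than $\alpha_\varphi+\varepsilon$.
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Influence Maximization in Undirected Graphs}

By~\eqref{eq:live}, we must simulate a chain by a simple random walk. Three things have to be arranged. The walk must move forward, so we let the degrees grow geometrically with the rank. It must not remember its previous clone, so we join the clones by expanders. It must end when the chain stops, so we send it into a clique, where it soon repeats a vertex.

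\begin{prop}\label{prop:graph}
Fix integers $H\ge1$ and $B\ge2$. Given a chain of height $H$ with common denominator $Q$, one can construct in time polynomial in $|V|$ and $Q$ a simple graph $G$, an integer $N$, and disjoint sets $X_v\subseteq V(G)$ with $|X_v|=\pi_vN$, for which the following holds. For every $S\subseteq V(G)$, with $p_v:=|S\cap X_v|/|X_v|$,
\[
\Big|\frac{\sigma(S)}{|V(G)|}-\Prob(K_p\ge1)\Big|=O\Big(\frac HB\Big(1+\frac{|S|}N\Big)\Big)\ .
\]
Here states with $\pi_v=0$ are discarded, and the implied constant is absolute.
\end{prop}

\begin{proof}
Put $N_0:=Q^H$, $n_v:=\pi_vN_0$ and $D_0:=B^{2H+6}N_0^2$. Choose a prime $m$ between $D_0B^H$ and $2D_0B^H$, and put $D:=D_0m$ and $N:=N_0m^2$. The graph has three kinds of vertices.
\begin{itemize}
\item \emph{Clones.} Let $X_v:=[n_v]\times\F_m^2$, taken disjoint for distinct $v$. Whenever $P(u,v)>0$, fix a set $J_{uv}\subseteq\F_m$ of size $\lfloor D_0B^{r(u)}P(u,v)/n_v\rfloor$. The number being rounded lies between $B$ and $m$. Join $(i,a,b)\in X_u$ to $(i',a',b')\in X_v$ if $aa'+b+b'\in J_{uv}$.
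\item \emph{Leaves.} Attach $\lfloor D\nu_v/\pi_v\rfloor$ vertices of degree one to each vertex of $X_v$.
\item \emph{Traps.} Add $BN$ disjoint cliques of size $w:=D/B^2$. They have $W:=DN/B$ vertices in total. Join each vertex of $X_u$ to $DB^{r(u)}P(u,\bot)\le W$ of these vertices. For each rank separately, assign these edges to the trap vertices in cyclic order.
\end{itemize}
At most $N$ clones have a given rank $r$, since the walk visits each rank at most once. So each trap vertex has at most $NDB^r/W=B^{r+1}$ neighbours of rank $r$.

\emph{Degrees.} The graph between $X_u$ and $X_v$ is biregular. A vertex of $X_u$ has $n_vm|J_{uv}|$ neighbours in $X_v$, and this number lies between $(1-1/B)DB^{r(u)}P(u,v)$ and $DB^{r(u)}P(u,v)$. A vertex of $X_v$ has at most $DB^{r(u)}\pi_uP(u,v)/\pi_v$ neighbours in $X_u$. Since $\pi_v=\nu_v+\sum_u\pi_uP(u,v)$, its leaves and its neighbours of lower rank number at most $DB^{r(v)-1}$. Every vertex of $X_v$ therefore has degree $(1\pm1/B)DB^{r(v)}$.

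\emph{The ideal walk.} Consider the following walk on $G$. It starts at a uniform vertex of $X_v$, with $v\sim\nu$. From a vertex of $X_u$, it draws a state $v$ or the symbol $\bot$ from $P(u,\cdot)$. It then moves to a uniform neighbour in $X_v$, or to a uniform trap neighbour, where it ends. By the degree estimates, each of its steps is within total variation distance $2/B$ of a step of the simple random walk.

There are at most $HN$ clones and $DN/B$ trap vertices, and rounding removes at most $HN$ of the nominal $DN$ leaves. So the simple random walk from a uniform vertex can be coupled with the ideal walk in such a way that, except with probability $O(H/B)$, it starts at a leaf and then follows the ideal walk to its end. No vertex is repeated during this time. The starting vertex is a seed with probability $|S|/|V(G)|=O(|S|/(BN))$.

\emph{The traps.} By biregularity, the ideal walk visits each clone with probability $1/N$. From a clone of rank $r$, it takes each trap edge with probability $1/(DB^r)$. It therefore ends at a given trap vertex with probability at most $HB/(ND)$, and in a given clique with probability at most $H/(BN)$. The probability that its clique contains a seed is at most $H|S|/(BN)$.

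A trap vertex has at most $h:=HB^{H+1}$ neighbours outside its clique. The simple random walk leaves the clique during its first $\lceil\sqrt w\rceil$ steps there with probability $O(h/\sqrt w)$. If it has neither left nor repeated a vertex by then, each later step is at least $\sqrt w/h$ times more likely to repeat a vertex of the clique than to leave. So it leaves before repeating a vertex with probability $O(h/\sqrt w)$. This is $O(H/B)$, because $w\ge B^{2H+4}$.

By~\eqref{eq:live}, it follows that, up to the stated error, $\sigma(S)/|V(G)|$ is the probability that the ideal walk visits a clone in $S$.

\emph{Mixing.} Fix $s\in\F_m$, and let $A_s$ be the $0/1$ matrix of the relation $aa'+b+b'=s$ on $\F_m^2$. All its row and column sums are $m$. Two distinct rows have inner product $1$ if their first coordinates differ, and $0$ otherwise. Hence $A_sA_s^{\top}\preceq mI+\mathbf 1\mathbf 1^{\top}$, and $A_s/m$ has norm at most $m^{-1/2}$ on functions of mean zero. The transition operator of the ideal walk from $X_u$ to $X_v$ averages over the index $i'$ and applies an average of the matrices $A_s/m$. For the uniform $L^2$ norms, it is thus within $m^{-1/2}$ of the operator that moves to a uniform vertex of $X_v$.

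Condition on the trajectory $\Gamma$ of the chain. The probability that the ideal walk avoids $S$ on the clones is the mean of a product of these transition operators and of multiplications by $\mathbf 1_{X_v\setminus S}$, applied to the constant function $1$. All the factors are contractions. Replacing the transition operators one at a time shows that this probability is within $Hm^{-1/2}\le H/B$ of $\prod_{v\in\Gamma}(1-p_v)$. Averaging over $\Gamma$ ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:LT}]
We may assume that $\varepsilon<1$. Take the chain of Theorem~\ref{theo:poisson} with $x=1$ and $\theta=\varepsilon^2/6$. Apply Proposition~\ref{prop:graph} with a constant $B$ so large that the error is at most $\varepsilon/2$ whenever $|S|\le2N/\varepsilon$. Put $k:=\lfloor(1+\theta)N\rfloor$.

In the YES case, let $S_0$ be the given set of states and take $S:=\bigcup_{v\in S_0}X_v$. Then $|S|=N\,\E K_{S_0}\le k$ and $\sigma(S)/|V(G)|\ge1-\theta-\varepsilon/2\ge1-\varepsilon$.

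In the NO case, put $t:=|S|/k$. If $t>1/\varepsilon$, then $e^{-t}<\varepsilon$ and there is nothing to prove. Otherwise, $\E K_p\le|S|/N\le(1+\theta)t\le2/\varepsilon$. By~\eqref{eq:void} and the inequality $e^{-t}-e^{-(1+\theta)t}\le\theta$,
\[
\frac{\sigma(S)}{|V(G)|}\le1-e^{-t}+\theta+\frac{2\theta}\varepsilon+\frac\varepsilon2\le1-e^{-t}+\varepsilon\ .\qedhere
\]
\end{proof}

\subsection{Influence Maximization in Acyclic Networks}

In a directed acyclic network, $\sigma(S)$ can be computed exactly in linear time~\cite{CYZ10}. Theorem~\ref{theo:LT} holds for these networks too, by a simpler construction. Take the cloned chain of Section~\ref{sec:clones}, and let $w_{uv}$ be its transition probabilities. Add $BHN$ new vertices, each of which weighs the clones according to the initial distribution. The walk from a new vertex is a run of the chain, and the clones form at most a fraction $1/B$ of all vertices. So the conclusion of Proposition~\ref{prop:graph} holds for this network, and the rest of the proof is unchanged.

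\subsection{Intercepting Markovian Traffic}

Berman, Krass and Xu~\cite{BKX95} study the placement of $k$ facilities so as to intercept customers who travel according to a Markov chain. Closely related problems arise when sensors must detect a Markovian evader~\cite{GHP09}. Theorem~\ref{theo:phi} gives the limits of approximation for such placements, already with a single acyclic chain. If one visit to a facility is enough, the bound is $1-e^{-1}$. If each visit succeeds independently with probability $\rho$, the normalized reward is $\varphi(j)=(1-(1-\rho)^j)/\rho$ and the bound is $(1-e^{-\rho})/\rho$. If up to $\ell$ visits count, it is $1-\ell^\ell e^{-\ell}/\ell!$. These values of $\alpha_\varphi$ are computed in~\cite{BFF21}.

\section*{Conclusion}

Under the Unique Games Conjecture, restricting a concave coverage problem to the trajectories of a Markov chain leaves its approximation threshold unchanged. As a consequence, the greedy algorithm is optimal for influence maximization in the linear threshold model, on directed and on undirected graphs.

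We have not obtained these results from $\mathrm{P}\ne\mathrm{NP}$ alone. Any unconditional proof of Proposition~\ref{prop:cyclic} would do so. Our trajectories have constant length, but the constant grows very quickly with $1/\varepsilon$, and it would be useful to know how much can be gained on cascades of small depth. The exact threshold for independent cascades on undirected graphs is also not settled by this work.

\appendix

\section{Hardness of Cyclic Systems}
\label{app:cyclic}

We use the Unique Games Conjecture~\cite{Khot02} in its customary regular form. An instance is a biregular bipartite graph $(U,W,E)$ with a permutation $\psi_e$ of $[R]$ on each edge. A labeling $L$ satisfies $e=(u,w)$ if $\psi_e(L(u))=L(w)$. The conjecture states that for every $\zeta>0$ there is an $R$ for which it is NP-hard to distinguish instances where some labeling satisfies a fraction $1-\zeta$ of the edges from instances where none satisfies more than a fraction $\zeta$.

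For $f:\Z_q^R\to[0,1]$, put $\Stab_{1-\xi}(f):=\E[f(y)f(y')]$. Here $y$ is uniform, and $y'$ is obtained from $y$ by resampling each coordinate independently with probability $\xi$. Let $\Inf_i^{\le s}(f)$ be the sum of $|\hat f(\chi)|^2$ over the characters $\chi$ that depend on coordinate $i$ and on at most $s$ coordinates in all. This quantity is convex in $f$ and at most $1$, and $\sum_i\Inf_i^{\le s}(f)\le s$.

For $\mu\in[0,1]$, let $\mathcal N_\rho(\mu):=\Prob(X\le t,\,Y\le t)$, where $X$ and $Y$ are standard Gaussians with correlation $\rho$, and $t$ is defined by $\Prob(X\le t)=\mu$.

\begin{theo}[Majority Is Stablest~\cite{MOO10}]\label{theo:MIS}
For all $q\ge2$, $\xi\in(0,1)$ and $\kappa>0$, there are an integer $s$ and a number $\lambda>0$, independent of $R$, with the following property. Every $f:\Z_q^R\to[0,1]$ with $\max_i\Inf_i^{\le s}(f)\le\lambda$ satisfies
\[
\Stab_{1-\xi}(f)\le\mathcal N_{1-\xi}(\E f)+\kappa\ .
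\]
\end{theo}

\begin{lem}\label{lem:gauss}
For $\mu\in[0,1]$ and $\xi\in(0,1)$, we have $\mu-\mathcal N_{1-\xi}(\mu)\ge\frac12\sqrt\xi\,\min\{\mu,1-\mu\}^2$.
\end{lem}

\begin{proof}
We may assume that $0<\mu<1$. The derivative of $\mathcal N_\rho(\mu)$ in $\rho$ is the joint density of $(X,Y)$ at $(t,t)$, and $\mathcal N_1(\mu)=\mu$. Hence
\[
\mu-\mathcal N_{1-\xi}(\mu)=\int_{1-\xi}^1\frac{e^{-t^2/(1+\rho)}}{2\pi\sqrt{1-\rho^2}}\,d\rho\ge\frac{e^{-t^2}}{2\pi}\arccos(1-\xi)\ge\frac{e^{-t^2}\sqrt{2\xi}}{2\pi}\ .
\]
The Gaussian tail bound $\min\{\mu,1-\mu\}\le\frac12e^{-t^2/2}$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cyclic}]
The construction and the decoding follow~\cite{KKMO07}. Take $s$ and $\lambda$ from Theorem~\ref{theo:MIS} with $\kappa=\xi/4$. Start from a unique game with $\zeta<\min\{\xi/2,\ \xi\lambda^2/(4s)\}$.

Let $Z:=W\times\Z_q^R$, and let $(w,x)+1$ be obtained by adding $1$ to every coordinate of $x$. One step of $T$ from $(w,x)$ is as follows.
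\begin{enumerate}
\item Choose a uniform edge $e=(u,w)$ at $w$, and put $y:=x\circ\psi_e$.
\item Resample each coordinate of $y$ independently with probability $\xi$, to get $y'$.
\item Choose a uniform edge $e'=(u,w')$ at $u$, and move to $(w',\,y'\circ\psi_{e'}^{-1})$.
\end{enumerate}
The first and third operators are adjoint for the uniform measures, and the second is symmetric and positive semidefinite. So $T$ is symmetric and positive semidefinite. All three commute with the shift. By biregularity, the entries of $T$ have a common denominator of polynomial magnitude.

\emph{Completeness.} Given a labeling $L$ that satisfies a fraction $1-\zeta$ of the edges, put $\ell(w,x):=x_{L(w)}$. A step of $T$ preserves $\ell$ unless $e$ or $e'$ is violated or the coordinate $L(u)$ is resampled. This has probability at most $2\zeta+\xi\le2\xi$.

\emph{Soundness.} Given $b:Z\to\{0,1\}$, define
\[
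f_u(y):=\E_{e=(u,w)}\big[b(w,\,y\circ\psi_e^{-1})\big]\ ,\qquad \mu_u:=\E f_u\ ,\qquad m_u:=\min\{\mu_u,1-\mu_u\}\ .
\]
Call $u$ \emph{influential} if $\Inf_i^{\le s}(f_u)>\lambda$ for some $i$, and label it with such an $i$. By convexity, at least a fraction $\lambda/2$ of the edges $e=(u,w)$ at $u$ have $\Inf_{\psi_e(i)}^{\le s}(b(w,\cdot))\ge\lambda/2$. For each $w$, at most $2s/\lambda$ coordinates of $b(w,\cdot)$ have such an influence. Label $w$ with one of them at random, or arbitrarily if there is none. If a fraction $\xi$ of $U$ were influential, this labeling would satisfy a fraction $\xi\lambda^2/(4s)>\zeta$ of the edges in expectation. So less than a fraction $\xi$ of $U$ is influential.

We have $\Sen_T(b)=2\,\E_u\big[\mu_u-\Stab_{1-\xi}(f_u)\big]$. If $u$ is not influential, Theorem~\ref{theo:MIS} and Lemma~\ref{lem:gauss} show that its term is at least $\frac12\sqrt\xi\,m_u^2-\xi/4$. If $u$ is influential, its term is nonnegative, and hence at least $\frac12\sqrt\xi\,m_u^2-1/8$. Therefore
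\[
\Sen_T(b)\ge\sqrt\xi\;\E_u[m_u^2]-\xi\ .
\]
Finally, generate a uniform $z=(w,x)$ by choosing a uniform $u$, a uniform edge $(u,w)$, and a uniform $x$. Given $u$, the Boolean variables $b(z)$ and $b(z+1)$ both have mean $\mu_u$, so they differ with probability at most $2m_u$. Thus
\[
\Sen_+(b)^2\le4\,\E_u[m_u^2]\le\frac{4\big(\Sen_T(b)+\xi\big)}{\sqrt\xi}\ .\qedhere
\]
\end{proof}

\end{document}
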